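\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\A{\mathbf{A}}
\def\Qbar{\overline{\Q}}
\def\g{\mathfrak{g}}
\def\fl{\mathfrak{l}}
\def\m{\mathfrak{m}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
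\DeclareMathOperator{\ad}{ad}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}

\begin{document}

\title{Compatible Systems of Galois Representations With Prescribed Adjoint Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Serre asked in \cite[\S 8]{SerreMotives} which reductive groups are Galois groups of motives, and he singled out $G_2$ and $E_8$ as test cases. If the Galois group of a motive is understood to be the Zariski closure of the image of an $\ell$-adic realization, then every exceptional type is now known to occur over some number field. Dettweiler and Reiter \cite{DR} obtained $G_2$, Yun \cite{Yun} obtained $G_2$, $E_7$ and $E_8$, and $F_4$ follows from \cite{GLY} and \cite{Faergeman}. Boxer, Calegari, Emerton, Levin, Madapusi Pera and Patrikis \cite{BCELMP} constructed compatible systems of type $E_6$ over CM fields. Their systems extend to the totally real subfield, with an $L$-group as monodromy group. They asked whether $E_6$ occurs over $\Q$, and whether it occurs with rational coefficients. More recently, Kr\"amer, Litt and Maculan \cite{KLM} found $E_6$-local systems on finite covers of the moduli space of cubic threefolds.

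Behind these examples lies an inverse Galois problem: given a number field $F$, which reductive groups $G$ occur over $F$ itself? (For connected $G$, $F=\Q$, and representations which need not come from geometry, see Tang \cite{Tang}.) The component group $\pi_0(G)$ must be a Galois group over $F$, so this problem contains the classical one. We show that when $G^\circ$ is adjoint there is no other condition. One may even prescribe the extension of $F$ cut out by the component group.

Write $\Gamma_F$ for the absolute Galois group of $F$. Consider a family of continuous $\Q_\ell$-representations $r_\ell$ of $\Gamma_F$, one for each prime $\ell$. We call it \emph{compatible} if, for $v$ outside a finite set independent of $\ell$ and $v\nmid\ell$, the representation $r_\ell$ is unramified at $v$ and its characteristic polynomial of Frobenius is rational and independent of $\ell$. We call it \emph{motivic} if there is a smooth projective $Z/F$ such that every $r_\ell$ is a subrepresentation of $\bigoplus_i H^{2i}(Z_{\overline F},\Q_\ell(i))$.

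\begin{theorem}\label{theorem:main}
Let $F$ be a number field, and let $G$ be a linear algebraic group over $\Qbar$ whose identity component is semisimple and adjoint. Let $\psi\colon\Gamma_F\to\pi_0(G)$ be a continuous surjection, and let $\Sigma$ be a finite set of primes. Then there are a $\Q$-form $\cG$ of $G$, with constant component group, and continuous homomorphisms
\[
r_\ell\colon\Gamma_F\longrightarrow\cG(\Q_\ell)
\]
lifting $\psi$, one for every prime $\ell$, such that:
\begin{itemize}
\item The image of $r_\ell$ is Zariski dense in $\cG$ for every $\ell\in\Sigma$.
\item In the faithful representation $\Lie(\cG)\oplus\Q[\pi_0(G)]$, the $r_\ell$ form a motivic compatible system.
\end{itemize}
\end{theorem}

Say that $G$ \emph{occurs over $F$} if the conclusion of the theorem holds for some $\psi$ and every $\Sigma$.

\begin{corr}\label{corr:main}
Let $F$ be any number field.
\begin{enumerate}
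\item A group $G$ with $G^\circ$ semisimple and adjoint occurs over $F$ if and only if $\pi_0(G)$ is a Galois group over $F$. By Shafarevich's theorem, this holds whenever $\pi_0(G)$ is solvable.
\item Let $H$ be a simply connected semisimple group over $F$, split by a finite Galois extension $F'/F$. Then the $L$-group $\widehat H\rtimes\Gal(F'/F)$ occurs over $F$, compatibly with its projection to $\Gal(F'/F)$.
\end{enumerate}
\end{corr}

For example, the adjoint group of type $E_6$ occurs over $\Q$ with rational coefficients. So does its automorphism group, for any prescribed quadratic field, real or imaginary. So does the triality group $\mathrm{PSO}_8\rtimes S_3$, for any prescribed $S_3$-extension.

The strategy is modelled on Matzat's GAR realizations of finite simple groups \cite[Ch.~IV]{MM}. For each simple Lie algebra $\g$ we find a local system of geometric origin, with monodromy $\Int(\g)$, on an open subset of a \emph{linear} representation of $\Out(\g)$. It is symmetric under $\Out(\g)$, which acts on its monodromy group by outer automorphisms. Twisting the base by a Galois cocycle then changes the outer Galois action at will, and the twisted base is still rational. Yun suggested in the introduction to \cite{Yun} that his construction should have variants with disconnected monodromy. Our families are obtained differently.

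The main work is in types $D_r$ and $E_6$. There we write down a representation of the affine braid group by long root elements. Its analogue in type $A$ is the Burau representation at $-1$. That long root elements arranged along an affine Dynkin diagram generically generate the corresponding simple Lie algebra is due to Draisma and in~'t~panhuis \cite{DP}. In a minuscule representation, our braid group representation factors through the affine Hecke algebra at $q=-1$. This allows us to find it inside the monodromy of a spherical function on the split real group, using the theory of Heckman and Opdam. Harish-Chandra's integral then shows that it comes from geometry. Descent to $\Q$ and compatibility follow from rigidity. For compatibility we use companions, as Esnault and Groechenig do in \cite{EG}.

Theorem~\ref{theorem:main} falls short of a complete answer to Serre's question in the following ways.

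\begin{remark}{\bf The centre.}
We do not treat groups for which $G^\circ$ has a non-trivial centre. Further conditions are needed there. For instance, $\mathbf{G}_m^2$ does not occur over $\Q$, because every Hodge--Tate character of $\Gamma_\Q$ is a power of the cyclotomic character times a character of finite order.
\end{remark}

\begin{remark}{\bf Cycles and the set $\Sigma$.}
As in \cite{BCELMP}, we show that our representations occur in cohomology, but not that they are cut out by algebraic correspondences. Unlike \cite{BCELMP}, we prove density for any given finite set of primes, and not for all primes at once.
\end{remark}

\section{The braid group representation}\label{section:braid}

Let $H$ be a pinned simply connected group over $\Q$ of type $D_r$ ($r\ge4$), $E_6$ or $E_7$. Write $T$ for its maximal torus, $W$ for the Weyl group, and $\Lambda=X_*(T)$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\varpi_1,\dots,\varpi_r$ the fundamental weights. Let $\theta$ be the highest root, and put $\alpha_0=-\theta$. Let $B=TU$ be the Borel subgroup containing the \emph{negative} root groups. Fix $j$ such that $\varpi_j$ is minuscule, choosing the vector representation in type $D_r$, and let $W_j$ be the stabilizer of $\varpi_j$.

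The fundamental characters identify $T/W$ with $\A^r$, and the pinned automorphisms of $H$ permute these coordinates. Put $X=T^{\mathrm{reg}}/W\subset\A^r$. Choose a base point $b\in T(\R)^\circ$ which is fixed by the pinned automorphisms and has $\alpha_i(b)>1$ for $1\le i\le r$.

We recall the structure of $\cB=\pi_1(X(\C),b)$ from \cite{vdL}, \cite[Part~I, Ch.~4]{HS} and \cite[Ch.~3]{Macdonald}. It is the Artin group of the affine Dynkin diagram, with generators $\sigma_0,\dots,\sigma_r$. For $i\ge1$, the loop $\sigma_i$ is the image of a path from $b$ to $s_ib$ making a half turn around the wall $\alpha_i=1$. The loops $\lambda(S^1)b$, suitably oriented, give commuting elements $Y^\lambda$ for $\lambda\in\Lambda$. For dominant $\lambda$, the element $Y^\lambda$ is the positive lift of the translation $t_\lambda$ in the affine Weyl group. For $i\geq 1$ we have
\begin{equation}\label{eq:bernstein}
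\sigma_iY^\lambda=Y^\lambda\sigma_i\ \text{ if }\langle\alpha_i,\lambda\rangle=0,\qquad
Y^\lambda=\sigma_iY^{\lambda-\alpha_i^\vee}\sigma_i\ \text{ if }\langle\alpha_i,\lambda\rangle=1.
\end{equation}
Let $\omega$ be the primitive cube root of unity such that $Y^\lambda$ multiplies the germ of the function $\varpi_j^{1/3}$ by $\omega^{\langle\varpi_j,\lambda\rangle}$.

For $0\le i\le r$, let $(e_i,h_i,f_i)$ be an $\mathfrak{sl}_2$-triple over $\Qbar$ with $e_i$ in the root space of $\alpha_i$ and $f_i$ in that of $-\alpha_i$. For $i\ge1$ we use the pinning, while $e_0$ may still be rescaled. Define
\[
g_i=\exp(h_i+e_i-f_i)\in H(\Qbar).
\]
This is the image of the unipotent matrix
\begin{equation}\label{eq:gi}
\begin{pmatrix}2&1\\-1&0\end{pmatrix}=\begin{pmatrix}1&-2\\0&1\end{pmatrix}\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}
Thus $g_i\in U_{\alpha_i}n_i$, where $n_i$ lifts the reflection in $\alpha_i$.

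\begin{lemma}\label{lemma:rep}
The assignment $\sigma_i\mapsto g_i$ defines a homomorphism $\rho\colon\cB\to H(\Qbar)$. There are constants $c_1,\dots,c_r$, all with the same square, such that $\rho(Y^{\alpha_i^\vee})\in\alpha_i^\vee(c_i)U$. By rescaling $e_0$ we may give $c_j$ any non-zero value.
\end{lemma}

\begin{proof}
The triples attached to non-adjacent nodes commute. Those attached to adjacent nodes $i,k$ are standard generators of a copy of $\mathfrak{sl}_3$, and in $\SL_3$ one computes
\[
g_ig_kg_i=\begin{pmatrix}2&2&1\\-2&-1&0\\1&0&0\end{pmatrix}=g_kg_ig_k.
\]
So $\rho$ exists.

Let $\lambda$ be dominant, and let $t_\lambda=s_{i_1}\cdots s_{i_m}$ be a reduced word. Moving all the $n_i$ to the right gives
\[
\rho(Y^\lambda)\in U_{\beta_1}\cdots U_{\beta_m}\,n_{i_1}\cdots n_{i_m}.
\]
Here the $\beta_k$ are the gradients of the affine roots which are positive on the fundamental alcove and negative on its translate by $\lambda$. They are therefore negative roots. The product of the $n_i$ lies in $T$, because $t_\lambda$ has trivial linear part. Hence $\rho(Y^\lambda)\in B$ for all $\lambda\in\Lambda$. Let $h(\lambda)$ be its image in $T$.

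For distinct $i,k\geq 1$, the weight $\varpi_k$ extends to a character of a parabolic subgroup containing $B$ and $g_i$. This character is trivial on the unipotent element $g_i$. The second relation in \eqref{eq:bernstein} then gives $\varpi_k(h(\alpha_i^\vee))=1$. So $h(\alpha_i^\vee)=\alpha_i^\vee(c_i)$ for some $c_i$.

Now map the minimal parabolic subgroup $\langle B,g_i\rangle$ onto $\mathrm{PGL}_2$. The image of $g_i$ is unipotent and lies outside the image of $B$, so its centralizer meets the image of $B$ trivially. By the first relation in \eqref{eq:bernstein}, $\alpha_i(h(\lambda))=1$ whenever $\langle\alpha_i,\lambda\rangle=0$. Taking $\lambda=\alpha_i^\vee+2\alpha_k^\vee$ with $k$ adjacent to $i$ gives $c_i^2=c_k^2$.

Finally, $c_j=\varpi_j(h(\theta^\vee))$ because $\varpi_j$ is minuscule. Since $t_{\theta^\vee}=s_0s_\theta$, the element $h(\theta^\vee)$ is $n_0$ times a product of the $n_i$ with $i\geq1$. Multiplying $e_0$ by $a$ multiplies $n_0$ by $\theta^\vee(a^{-1})$, and so multiplies $c_j$ by $a^{-1}$.
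\end{proof}

From now on we take $c_j=\omega^{-1}$. Then $\rho(Y^{2\lambda})\in\lambda(\omega)U$ for all $\lambda$. We include type $F_4$ in the next lemma for later use.

\begin{lemma}\label{lemma:dense}
Let $H'$ be simply connected of type $D_r$ $(r\geq4)$, $E_6$, $E_7$ or $F_4$, with negative Borel subgroup $B'=T'U'$. Suppose given:
\begin{enumerate}
\item a homomorphism $y\colon X_*(T')\to B'$ with $y(2\lambda)\in\lambda(\omega)U'$ for all $\lambda$;
\item for each simple root $\alpha$, a unipotent element $u_\alpha\notin B'$ of the minimal parabolic subgroup $\langle B',U_\alpha\rangle$, such that $y(\lambda)=u_\alpha\, y(\lambda-\alpha^\vee)\,u_\alpha$ for some $\lambda$.
\end{enumerate}
Then the $y(\lambda)$ and the $u_\alpha$ generate a Zariski dense subgroup of $H'$. In particular, $\rho$ has Zariski dense image.
\end{lemma}

\begin{proof}
Let $M$ be the Zariski closure. Give the long roots squared length $2$. Then every non-zero weight has squared length at least $1$, and a difference of two roots has squared length at most $8$. So the roots restrict to distinct non-trivial characters of $T'[3]$.

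The semisimple parts of the $y(2\lambda)$ commute. After conjugating by an element of $U'$, we may assume that they are the $\lambda(\omega)$. Then $T'[3]\subset M$. Every $y(\lambda)$ centralizes $T'[3]$, and so lies in $T'$. Moreover, $\Lie M$ is the sum of some root spaces and a subspace of $\Lie T'$. It contains $\log u_\alpha$, whose component in the root space of $\alpha$ is non-zero. Hence $\Lie M$ contains all the positive root spaces, and $M^\circ T'$ is a parabolic subgroup. It contains the $y(\lambda)$ and the $u_\alpha$.

If this subgroup were proper, some fundamental weight $\varpi_\alpha$ would extend to a character of it. The relation in (2) would give $\varpi_\alpha(y(\alpha^\vee))=1$, whereas (1) gives $\varpi_\alpha(y(\alpha^\vee))^2=\omega$. So $\Lie M$ contains every root space.
\end{proof}

A pinned automorphism $\tau$ of $H$ acts on $\cB$ by permuting $\sigma_1,\dots,\sigma_r$ and fixing $\sigma_0$. It also fixes $e_0$ and $f_0$, as $H$ is not of type $A_{2n}$. Therefore
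\begin{equation}\label{eq:tau}
\rho\circ\tau=\tau\circ\rho.
\end{equation}

\subsection{The minuscule representation}
Let $V$ be the representation of $H$ with lowest weight $-\varpi_j$. By Lemma~\ref{lemma:dense} it is an irreducible representation of $\cB$. Since $V$ is minuscule, $(g_i-1)^2=0$ on $V$. So $V_\C$ is a module over
\[
\cH=\C[\cB]\big/\big((\sigma_i-1)^2:0\le i\le r\big),
\]
the affine Hecke algebra at $q=-1$. Let $\cH_j$ be the subalgebra generated by the $Y^\lambda$ and the $\sigma_i$ with $i\ne0,j$. Then $\cH$ is a free right $\cH_j$-module of rank $|W/W_j|=\dim V$. The lowest weight vector of $V$ spans the character
\[
\zeta\colon\cH_j\to\C,\qquad\sigma_i\mapsto1,\quad Y^\lambda\mapsto\omega^{\langle\varpi_j,\lambda\rangle}.
\]
Comparing dimensions gives $V_\C\simeq\Ind\zeta=\cH\otimes_{\cH_j}\zeta$.

\begin{lemma}\label{lemma:hecke}
Let $M$ be an irreducible finite-dimensional $\cH$-module. Then $M\simeq V_\C$ if either of the following holds:
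\begin{enumerate}
\item $\zeta$ is a subquotient of $M|_{\cH_j}$;
\item the restrictions of $M$ and $V_\C$ to the group $Y^\Lambda$ have the same semisimplification.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $(-1)^{\mathrm{ht}(\lambda)}Y^\lambda$ are the usual Bernstein generators of $\cH$. So the Bernstein relations permute the characters of $Y^{2\Lambda}$ by the usual action of $W$. The weights in $W\varpi_j$ are distinct modulo $3X^*(T)$, since their differences have squared length at most $6$. Hence the character $\eta=\zeta|_{Y^{2\Lambda}}$ has stabilizer $W_j$.

Write $M[\eta]$ for the generalized $\eta$-eigenspace. This is an exact functor of $M$, and $M[\eta]$ is stable under $\cH_j$. Suppose that $N$ is an $\cH_j$-module with $N=N[\eta]$. Then $\Ind N$ has a $Y^{2\Lambda}$-stable filtration whose graded pieces have generalized eigencharacters $w\eta$, for $w\in W/W_j$. So $(\Ind N)[\eta]=N$.

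In case (1), take an irreducible $\cH_j$-submodule $N\subset M[\eta]$. Then $\Ind N$ surjects onto $M$, so $M[\eta]=N$. As $\zeta$ is a subquotient of $M[\eta]$, we get $N=\zeta$ and $M\simeq V_\C$. In case (2), $M[\eta]$ is a line on which $Y^\Lambda$ acts through $\zeta$. The $\sigma_i\in\cH_j$ are unipotent, so they fix it, and (1) applies.
\end{proof}

\section{Spherical functions}\label{section:spherical}

Let $S$ be a smooth connected variety over $\Qbar\subset\C$. An irreducible local system on $S(\C)$ is \emph{of geometric origin} if, on a dense Zariski open subset, it is a subquotient of some $R^if_!\C$, where $f$ is a morphism of varieties over $\Qbar$. By resolution of singularities and Deligne's semisimplicity theorem, it is then generically a direct summand of $R^if_*\C$ for a smooth projective $f$. The property passes to duals and to constituents of tensor products, and it can be checked on a finite \'etale cover.

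It also passes to the constituents of the restriction to any smooth subvariety. Indeed, extend $f$ to a projective morphism $\bar f$ over $S$ with smooth source. By the decomposition theorem \cite{BBD}, the local system is a summand of $R^i\bar f_*\C$ on all of $S$. Now apply proper base change.

\begin{prop}\label{prop:geometric}
The local system $V$ on $X$ is of geometric origin.
\end{prop}

\begin{proof}
Let $K\subset H$ be the fixed group of the Chevalley involution, so that $K(\R)$ is a maximal compact subgroup of $H(\R)$. Let $v$ be a highest weight vector in the representation of $H$ of highest weight $\varpi_j$. Give this representation a rational, positive definite, $K$-invariant symmetric form $(\ ,\ )$ for which the weight spaces are orthogonal. For $t\in T(\R)^\circ$ put
\[
\varphi(t)=\int_{K(\R)}(tkv,kv)^{1/3}\,dk .
\]
The integrand is $\|t^{1/2}kv\|^{2/3}$. So, up to a constant, this is Harish-Chandra's integral for a spherical function of $H(\R)$, evaluated at $t^{1/2}$. In particular $\varphi$ is analytic and $W$-invariant, and its germ at $b$ is fixed by $\sigma_1,\dots,\sigma_r$. Let $\cS$ be the $\cB$-module generated by this germ under analytic continuation.

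We use the following results of Heckman and Opdam; see \cite[Part~I, Ch.~4--5]{HS} or \cite[\S 6]{Opdam}. Their hypergeometric system with multiplicity $\kappa$ has rank $|W|$ on $X$ and has regular singularities. Its monodromy satisfies $(\sigma_i-1)(\sigma_i+e^{\pm2\pi\sqrt{-1}\kappa})=0$, where the sign depends on conventions. The spherical functions of a split real group solve this system, in the variable $t$, with $\kappa=1/2$. Thus $\cS$ is a finite-dimensional $\cH$-module.

The constituents of $\cS$ are of geometric origin. To see this, consider the smooth family
\[
Z=\{(t,k,y)\in T\times K\times\mathbf{G}_m:\ y^3=(tkv,kv)\}\longrightarrow T
\]
of relative dimension $d=\dim K$. The function $\varphi$ is the integral of the algebraic form $y\,dk$ over the compact cycle $\{k\in K(\R),\ y>0\}$. Over a dense Zariski open subset of $T$ the family is topologically locally trivial, and one continues $\varphi$ by transporting this cycle. So the pullback of $\cS$ to that subset is a subquotient of the local system $H_d(Z_t,\C)\simeq H^d_c(Z_t,\C)$.

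By Lemma~\ref{lemma:hecke}, it remains to show that $\zeta$ is a subquotient of $\cS|_{\cH_j}$. Let $\lambda_0\in\Lambda$ be a positive multiple of the $j$th fundamental coweight, and put
\[
D=\{t\in T^{\mathrm{reg}}(\C):\ |\alpha(t)|>1\text{ for all roots $\alpha$ with }\langle\alpha,\lambda_0\rangle>0\}.
\]
This set is stable under $W_j$, and under multiplication by $\lambda_0(z)$ for $|z|\ge1$. These two actions commute. The loops generating $\cH_j$ lie in $D/W_j$. By regularity, every $f\in\cS$ has an expansion at $z=\infty$ of the form
\[
f(\lambda_0(z)t)=\sum_{e,m}z^e(\log z)^m f_{e,m}(t).
\]
The $f_{e,m}$ are holomorphic on the universal cover of $D$, and $m$ is bounded. The exponents $e$ are rational by geometric origin. They are bounded above and lie in finitely many classes modulo $\Z$. Each map $f\mapsto f_{e,m}$ commutes with continuation along loops in $D/W_j$.

Put $a=\langle\varpi_j,\lambda_0\rangle/3$. Every weight $\mu\ne\varpi_j$ of our representation satisfies $\langle\mu,\lambda_0\rangle<\langle\varpi_j,\lambda_0\rangle$. So for $t\in T(\R)^\circ$, dominated convergence gives
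\[
\lim_{z\to+\infty}z^{-a}\varphi(\lambda_0(z)t)=C\,\varpi_j(t)^{1/3},
\qquad C=\int_{K(\R)}\left(\frac{(kv,v)^2}{(v,v)}\right)^{1/3}dk>0 .
\]
Thus $\varphi_{a,0}=C\varpi_j^{1/3}$ on the real points near $b$, and hence everywhere. This function spans a copy of $\zeta$ inside the image of $\cS$ under $f\mapsto f_{a,0}$.
\end{proof}

\section{From rigidity to compatible systems}\label{section:rigid}

Let $\g$ be a semisimple Lie algebra over $\Qbar$, and put $O=\Out(\g)$. In this section, $X$ is any $O$-stable dense open subset of a non-zero faithful representation of $O$ over $\Q$. Let $\Omega$ be the maximal extension of $\Qbar(X)$ unramified over $X_{\Qbar}$, and put $\Pi_X=\Gal(\Omega/\Q(X)^O)$. There is an exact sequence
\[
1\to\pi_1(X_{\Qbar})\to\Pi_X\to O\times\Gamma_\Q\to1 .
\]
A number field $F$ and a homomorphism $\phi\colon\Gamma_F\to O$ determine a twisted form $X_\phi$ of $X_F$. Its fundamental group is the preimage in $\Pi_X$ of the graph of $\phi$. By Hilbert's Theorem 90, $X_\phi$ is an open subset of an affine space over $F$.

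\begin{df}\label{df:family}
A \emph{symmetric family} for $\g$ consists of such an $X$, a $\Q$-form $\fl$ of $\g$ for which $\Out(\fl)$ is a constant group scheme, and continuous homomorphisms $\rho_\ell\colon\Pi_X\to\Aut(\fl)(\Q_\ell)$ for all $\ell$, with the following properties.
\begin{enumerate}
\item The Zariski closure of $\rho_\ell(\pi_1(X_{\Qbar}))$ is $\Int(\fl)$.
\item The induced map $O\times\Gamma_\Q\to O$ is $(\tau,\gamma)\mapsto\tau\delta(\gamma)$, for a homomorphism $\delta$ from $\Gamma_\Q$ to the centre of $O$ which is independent of $\ell$.
\item For all $F$, all $\phi$ and all $x\in X_\phi(F)$, the resulting representations of $\Gamma_F$ on $\fl\otimes\Q_\ell$ form a motivic compatible system.
\end{enumerate}
\end{df}

For the rest of this section $\g$ is simple. Let $\cL$ be a local system of $\Q$-Lie algebras on $X(\C)$ whose fibre $\fl$ is a form of $\g$. Suppose that $\cL$ is of geometric origin and that its algebraic monodromy group is $\Int(\fl)$. It then gives continuous representations $\rho_\ell$ of $\pi_1(X_{\Qbar})$. The centralizer of $\Int(\g)$ in $\Aut(\g)$ is trivial, which has the following consequence.

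\begin{quote}
$(*)$ Let $\Pi$ be a group containing $\pi_1(X_{\Qbar})$ as a normal subgroup. Then $\rho_\ell$ extends to a homomorphism $\Pi\to\Aut(\fl)(\Qbar_\ell)$ if and only if $\Pi$ fixes its $\Aut(\fl)(\Qbar_\ell)$-conjugacy class. The extension is unique, and therefore takes values in $\Aut(\fl)(\Q_\ell)$.
\end{quote}

\begin{lemma}\label{lemma:motivic}
Suppose that $\rho_\ell$ extends to $\Pi_X$ for every $\ell$. Then the extensions are continuous. Moreover, there is an $O$-stable dense open $X'\subset X$ such that the fibres at every point $x\in X'_\phi(F)$ form a motivic system, for all $F$ and $\phi$.
\end{lemma}

\begin{proof}
Choose $X'$ so that $\cL$ is a summand of the cohomology of a smooth projective family over $X'_{\Qbar}$, of relative dimension $d$. Given $\phi$, this family descends to $(X'_\phi)_{F'}$ for some finite extension $F'/F$. Composing with $(X'_\phi)_{F'}\to X'_\phi$, we obtain a smooth projective $f\colon Z\to X'_\phi$ such that $\cL$ is a summand of some $R^if_*\Q$.

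Let $\m\subset\End(R^if_*\Q)$ be the Lie algebra of the geometric monodromy group. It is semisimple and surjects onto $\fl$. The complement of the kernel is a simple ideal $\mathfrak a$, isomorphic to $\cL$ as a local system of Lie algebras. The group $\pi_1(X'_\phi)$ normalizes the geometric monodromy group, so it permutes the simple ideals of $\m\otimes\Q_\ell$. Distinct simple ideals are non-isomorphic as $\m$-modules, and the isomorphism class of $\cL\otimes\Q_\ell$ is Galois invariant. Hence $\mathfrak a\otimes\Q_\ell$ is stable under $\pi_1(X'_\phi)$. By $(*)$ the action on it is $\rho_\ell$. In particular, $\rho_\ell$ is continuous. Finally, by Poincar\'e duality and the K\"unneth formula,
\[
\mathfrak a\otimes\Q_\ell\subset\End(R^if_*\Q_\ell)\subset R^{2d}(f\times f)_*\Q_\ell(d).\qedhere
\]
\end{proof}

A \emph{rational arc} in $X$ is a morphism $C\smallsetminus\{c\}\to X$, where $C$ is a smooth curve over $\Q$ and $c\in C(\Q)$. A small loop around $c$ gives a conjugacy class in $\pi_1(X(\C))$.

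\begin{df}
An irreducible $\Qbar$-local system $V$ on $X(\C)$ is \emph{arc-rigid} if there is a finite set of rational arcs such that:
\begin{enumerate}
\item the monodromy of $V$ along each of these arcs has eigenvalues in $\mu_6$;
\item every irreducible complex local system whose monodromy along each of these arcs is conjugate to that of $V$ is isomorphic to $V_\C$.
\end{enumerate}
\end{df}

We write $\ad V\subset\End(V)$ for the Lie algebra of the algebraic monodromy group of $V$, regarded as a local system of Lie algebras.

We shall use the theorem on companions \cite{Lafforgue,DeligneFinitude,Drinfeld}, in the following form. Let $S$ be a smooth connected variety over a finite field of characteristic $p$. Fix embeddings $\iota\colon\Qbar\to\Qbar_\ell$ and $\iota'\colon\Qbar\to\Qbar_{\ell'}$, with $\ell,\ell'\ne p$. An irreducible lisse $\Qbar_\ell$-sheaf on $S$ with determinant of finite order is pure, and its Frobenius polynomials have algebraic coefficients. There is a unique irreducible lisse $\Qbar_{\ell'}$-sheaf, its \emph{companion}, whose Frobenius polynomials are obtained by applying $\iota'\iota^{-1}$. Passing to companions preserves geometric irreducibility. After restriction to any curve, companions have matching Weil--Deligne representations at the punctures, by \cite[9.8]{DeligneConstantes} and \cite[1.8.4]{WeilII}. In particular, they preserve tameness \cite{KS}.

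\begin{prop}\label{prop:criterion}
Let $V$ be an arc-rigid local system of geometric origin on $X$. Suppose that $\ad V$ has fibre $\g$ and algebraic monodromy group $\Int(\g)$, and that:
\begin{enumerate}
\item[(a)] every irreducible constituent of $\End(V)$ of rank $\dim\g$ is isomorphic to $\ad V$;
\item[(b)] $\tau^*\ad V\simeq\ad V$ for all $\tau\in O$, and the resulting map $O\to\Out(\g)$ is the identity.
\end{enumerate}
Then $\ad V$ gives a symmetric family for $\g$ on a dense open subset of $X$. The associated $\ell$-adic sheaves are compatible on the whole of $X$.
\end{prop}

\begin{proof}
\emph{Descent.} Conjugate the coefficients of $V$ by an element of $\Gamma_\Q$. Along the chosen arcs, this either preserves all the conjugacy classes of local monodromy or inverts them all. So the conjugate is $V$ or $V^\vee$, and in both cases $\ad V$ is unchanged up to isomorphism. These isomorphisms of local systems of Lie algebras are unique. They therefore form a descent datum, and $\ad V$ has a $\Q$-form $\cL$, with fibre $\fl$. By uniqueness again, the isomorphisms in (b) are defined over $\Q$. So every component of $\Aut(\fl)$ has a rational point, and $\Out(\fl)$ is constant.

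Let $V_\iota$ be the $\ell$-adic sheaf on $X_{\Qbar}$ attached to $V$ and $\iota$. For $\gamma\in\Gamma_\Q$, the monodromy of the Galois conjugate of $V_\iota$ along a rational arc is a power of that of $V_\iota$, with exponent given by the cyclotomic character. So this conjugate is $V_\iota$ or $V_\iota^\vee$. By (b) and $(*)$, $\rho_\ell$ extends to $\Pi_X$, and Lemma~\ref{lemma:motivic} applies.

\emph{Compatibility.} Fix $F$ and $\phi$, and let $\cL_\ell$ be the resulting sheaf on $X_\phi$. Choose $N$, independent of $\ell$, such that $\phi$ is unramified outside $N$ and the following have good reduction outside $N$: a normal crossings compactification of $X$, the chosen arcs, and a smooth projective family over a dense open subset of $X$ whose cohomology contains $V$. By purity of the branch locus, $\cL_\ell$ extends to a lisse sheaf on the model of $X_\phi$ over $\mathcal O_F[1/N\ell]$.

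Let $v\nmid N\ell\ell'$ be a place of $F$ with residue field $k$, and let $S/k$ be the special fibre of this model. The sheaves $V_\iota$ and $V_{\iota'}$ factor through the specialization map
\[
\pi_1(X_{\Qbar})\twoheadrightarrow\pi_1^{\mathrm{tame}}(S_{\bar k}).
\]
As $V_\iota$ is a geometric constituent of a sheaf defined over a finite field, it descends to $S_{k'}$ for some finite extension $k'/k$. After a twist, we may assume that its determinant has finite order. Let $V'$ be its companion. Then $V'$ is tame and geometrically irreducible, so it gives an irreducible local system on $X(\C)$. Its monodromy along each chosen arc is conjugate to that of $V_{\iota'}$. By arc-rigidity, $V'$ is geometrically isomorphic to $V_{\iota'}$.

Now let $\cL'$ be the companion of $\cL_\ell\otimes\Qbar_\ell$ on $S$. By $(*)$, the latter sheaf is a subsheaf of $\End(V_\iota)$ over $k'$. So $\cL'$ is geometrically a constituent of $\End(V_{\iota'})$. By (a), we have $\cL'\simeq\cL_{\ell'}\otimes\chi$ for a character $\chi$ of $\Gal(\bar k/k)$. The Lie bracket makes $\cL_\ell$ a constituent of $\bigwedge^2\cL_\ell$. Passing to companions, we see that $\cL_{\ell'}\otimes\chi$ is a constituent of $(\bigwedge^2\cL_{\ell'})\otimes\chi^2$. But $\Hom_\g(\bigwedge^2\g,\g)$ is spanned by the bracket, which is Frobenius invariant. Hence $\chi=1$.

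This holds for all $\iota$ and $\iota'$, including those with $\ell=\ell'$. So the Frobenius polynomials of $\cL_\ell$ are rational and independent of $\ell$. A point of $X_\phi(F)$ is integral at almost all places, and condition (3) of Definition~\ref{df:family} follows for the open set $X'$.

\emph{The outer action.} By (b), the map $O\times\Gamma_\Q\to O$ has the form $(\tau,\gamma)\mapsto\tau\delta_\ell(\gamma)$, where $\delta_\ell$ takes values in the centre of $O$. This centre has order at most $2$, so $\delta_\ell$ is determined by its kernel. In a compatible system, the preimage of the identity component of the monodromy group is independent of $\ell$, by a theorem of Serre; see \cite[Prop.~6.14]{LP}. Applying this to $\pi_1(X)$ shows that $\delta_\ell$ is independent of $\ell$.
\end{proof}

\section{Families for the simple Lie algebras}

\begin{theorem}\label{theorem:families}
Every simple Lie algebra has a symmetric family.
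\end{theorem}

We go through the types in turn. Condition (a) of Proposition~\ref{prop:criterion} is clear for the standard representations of the classical groups. It also holds for the smallest representations of $G_2$, $E_6$ and $E_7$, where $\End(V)$ decomposes as
\[
1+7+14+27,\qquad1+78+650,\qquad1+133+1463+1539 .
\]

\subsection{Types \texorpdfstring{$D_r$, $E_6$ and $E_7$}{D, E6 and E7}}\label{subsection:DE}
Take $X$ and $V$ from Section~\ref{section:braid}. The monodromy is given by Lemma~\ref{lemma:dense}, geometric origin by Proposition~\ref{prop:geometric}, and condition (b) by \eqref{eq:tau}. It remains to show that $V$ is arc-rigid.

For the first arc, take a line transversal to the discriminant at a smooth rational point. Its class is that of the $\sigma_i$, which are all conjugate. Next choose a finite set of strictly dominant $\lambda\in\Lambda$ which generates $\Lambda$ and surjects onto $\Lambda/6\Lambda$. For each of them take the arc $z\mapsto\lambda(z)$ at $z=\infty$. Its class is that of $Y^{\pm\lambda}$. By Lemma~\ref{lemma:rep}, all these classes have eigenvalues in $\mu_6$ on $V$.

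Let $M$ be an irreducible local system with conjugate monodromy along these arcs. The first arc shows that $M$ is an $\cH$-module. The other arcs show that the characters of $Y^\Lambda$ occurring in $M$ factor through $\Lambda/6\Lambda$, and that their sum is the same as for $V$. So $M\simeq V_\C$ by Lemma~\ref{lemma:hecke}.

\subsection{Types \texorpdfstring{$A$, $B$ and $C$}{A, B and C}}
Let $X=\A^1\smallsetminus\{\pm1\}$, let $m\ge2$, and let $z\in\{1,\omega\}$. By Levelt's theorem \cite[\S 3]{BH}, there is a unique irreducible local system $V$ of rank $m$ on $X$ whose monodromy at $\infty$ is a pseudo-reflection, and whose monodromies at $1$ and $-1$ have characteristic polynomials
\[
(x-1)^{m-1}(x-z)\qquad\text{and}\qquad(x+1)^{m-1}(x+z^{-1}).
\]
At these two points there is one Jordan block for each eigenvalue. The pseudo-reflection has determinant $(-1)^m$. Thus $V$ is arc-rigid. It is of geometric origin by Euler's integral for the hypergeometric function. If $z=\omega$, we assume that $m\ge3$.

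The connected monodromy group $M^\circ$ contains a unipotent element with a Jordan block of size greater than $m/2$. By Clifford theory, $M^\circ$ acts irreducibly. It lies in $\SL_m$ and is normalized by a pseudo-reflection, so it is $\SL_m$, $\mathrm{SO}_m$ or $\mathrm{Sp}_m$ \cite[Prop.~6.4]{BH}.

If $z=1$, then $V$ is self-dual and $M^\circ$ contains a single Jordan block of size $m$. So $M^\circ$ is $\mathrm{Sp}_m$ for even $m$ and $\mathrm{SO}_m$ for odd $m$. Here $O$ is trivial, and we obtain types $A_1$, $B$ and $C$.

If $z=\omega$, then the eigenvalues at $1$ are not a scalar multiple of their inverses. So $V$ is not a twist of its dual, and $M^\circ=\SL_m$. Let the non-trivial element $\tau\in O$ act on $\A^1$ by $-1$. By uniqueness, $\tau^*V\simeq V^\vee\otimes\varepsilon$, where $\varepsilon$ is the quadratic character ramified exactly at $\pm1$. So $\tau$ preserves $\ad V$ and induces the outer automorphism of $\mathfrak{sl}_m$. This gives type $A_{m-1}$.

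\subsection{Type \texorpdfstring{$F_4$}{F4}}
Take $X=T^{\mathrm{reg}}/W$ and $\cL$ as in \S\ref{subsection:DE} for type $E_6$, and let $\tau$ be the pinned involution. The fixed locus $X^\tau$ is a dense open subset of $\A^4$ containing the base point. The involution $\tau$ acts on $\cL|_{X^\tau}$. By \eqref{eq:tau}, its action on the fibre at $b$ is the pinned automorphism. We get a decomposition
\[
\cL|_{X^\tau}=\cL^+\oplus\cL^-
\]
into pieces of ranks $52$ and $26$, where the fibre of $\cL^+$ is a form of $\mathfrak f_4$. The $\ell$-adic realizations of both pieces are defined over $\Q$, because $\tau$ commutes with $\pi_1(X^\tau)$ in $\Pi_X$.

The following classes are represented by loops in $X^\tau$: the $Y^\lambda$ with $\tau\lambda=\lambda$, the $\sigma_i$ with $\tau i=i\geq1$, and the products $\sigma_i\sigma_{\tau i}$ with $\tau i\neq i$. For the last of these, one passes the two orthogonal walls at the same time. Their images under $\rho$ satisfy the hypotheses of Lemma~\ref{lemma:dense} for the group $H^\tau$ of type $F_4$. Indeed, $H^\tau$ is adjoint, so there is a $\tau$-invariant $\lambda$ with $\langle\alpha_i,\lambda\rangle=1$, and the required relation follows by applying \eqref{eq:bernstein} once or twice. Hence the algebraic monodromy group on $X^\tau$ is $H^\tau$, and both $\cL^\pm$ are absolutely irreducible.

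The local system $\cL^+$ is of geometric origin, by the remarks at the start of Section~\ref{section:spherical}. So Lemma~\ref{lemma:motivic} applies to it. Outside a finite set of primes independent of $\ell$, the reductions of $\cL^\pm_\ell$ remain geometrically irreducible. Their sums are compatible by Proposition~\ref{prop:criterion}. Since companions preserve rank, the $\cL_\ell^+$ are compatible too. This gives a symmetric family for $\mathfrak f_4$.

\subsection{Types \texorpdfstring{$G_2$ and $E_8$}{G2 and E8}}
Here $O$ is trivial, and the required families are already known. Dettweiler and Reiter \cite{DR} construct a local system of rank $7$ on $\A^1\smallsetminus\{0,1\}$ which is of geometric origin and has monodromy group $G_2$. Its local monodromies are an involution and two unipotent elements, and they determine it. So Proposition~\ref{prop:criterion} applies.

For the split group $E_8$, Yun \cite{Yun} constructs homomorphisms
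\[
\rho_\ell\colon\pi_1(\A^1_\Q\smallsetminus\{0,1\})\to E_8(\Q_\ell)
\]
with Zariski dense geometric image, whose adjoint fibres over number fields are motivic; see also the introduction to \cite{PatrikisKS}. These sheaves are Hecke eigenvalues. They are obtained by direct image with compact supports from the intersection complex of a Schubert variety, twisted by a sheaf of finite monodromy. None of the geometric data depends on $\ell$, so the $\rho_\ell$ are compatible by the Grothendieck--Lefschetz trace formula. This completes the proof of Theorem~\ref{theorem:families}.

\section{Motives over number fields}\label{section:main}

\begin{lemma}\label{lemma:product}
Every non-zero semisimple Lie algebra $\g$ has a symmetric family.
\end{lemma}

\begin{proof}
Write $\g=\bigoplus_{i\in I}\g_i$ with $\g_i$ simple. Choose symmetric families $(X_i,\fl_i,\rho_{i,\ell})$, using the same family for isomorphic factors. We have $\Out(\g)=(\prod_i\Out(\g_i))\rtimes P$, where $P$ is the group of permutations of isomorphic factors. This group acts linearly and faithfully on $X=\prod_iX_i$.

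By the K\"unneth formula for fundamental groups in characteristic zero, $\Pi_X$ is the semidirect product of $P$ with the fibre product of the $\Pi_{X_i}$ over $\Gamma_\Q$. It therefore acts on $\fl\otimes\Q_\ell$, where $\fl=\bigoplus_i\fl_i$. The group scheme $\Out(\fl)$ is constant, and conditions (1) and (2) of Definition~\ref{df:family} hold with $\delta=(\delta_i)_i$.

For (3), let $x\in X_\phi(F)$. Then $\Gamma_F$ permutes $I$ through $\phi$. Let $\Gamma_{F_i}$ be the stabilizer of $i$. The $i$th coordinate of $x$ is an $F_i$-point of a twist of $X_i$, and
\[
\fl\otimes\Q_\ell\simeq\bigoplus_{i\in\Gamma_F\backslash I}\Ind_{\Gamma_{F_i}}^{\Gamma_F}(\fl_i\otimes\Q_\ell).
\]
Induction and direct sums preserve motivic compatible systems.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
We may assume that $\g=\Lie G$ is non-zero. Conjugation gives a homomorphism $a\colon\pi_0(G)\to O=\Out(\g)$. Since $G^\circ$ is adjoint, the natural map
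\[
G\longrightarrow\Aut(\g)\times_O\pi_0(G)
\]
is an isomorphism on identity components and on component groups. So it is an isomorphism. Choose a symmetric family $(X,\fl,\rho_\ell)$ for $\g$, and put $\cG=\Aut(\fl)\times_O\pi_0(G)$.

Define $\phi=(a\circ\psi)\cdot\delta^{-1}\colon\Gamma_F\to O$. This is a homomorphism because $\delta$ is central. On $\pi_1(X_\phi)$, the outer action of $\rho_\ell$ is $\phi\delta=a\circ\psi$. We therefore get homomorphisms
\[
(\rho_\ell,\psi)\colon\pi_1(X_\phi)\longrightarrow\cG(\Q_\ell).
\]
The image of the geometric fundamental group is Zariski dense in $\cG^\circ$, and $\psi$ is surjective. So each of these homomorphisms has Zariski dense image.

This image is a compact $\ell$-adic Lie group. By Serre's form of the Hilbert irreducibility theorem \cite[\S 10.6]{SerreMW}, the specialization at $x\in X_\phi(F)$ has the same image, provided that $x$ lies outside a thin set. Since $X_\phi$ is open in an affine space, there is an $x$ outside the thin sets attached to all the $\ell\in\Sigma$. Let $r_\ell$ be the specialization at $x$. The representations on $\fl\otimes\Q_\ell$ form a motivic compatible system by Definition~\ref{df:family}. So do the permutation representations $\Q_\ell[\pi_0(G)]$.
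\end{proof}

Corollary~\ref{corr:main} follows at once, since the dual group of a simply connected semisimple group is adjoint.

\section{Complements}

The quotient in Theorem~\ref{theorem:main} need not be finite. The same argument solves every embedding problem with adjoint kernel. So, over any number field, the $\ell$-adic form of Serre's problem reduces to groups with no non-trivial connected normal subgroup of adjoint type.

\begin{corr}
Let $G\to G'$ be a surjection of linear algebraic groups over $\Qbar_\ell$, whose kernel $N$ is connected, semisimple and adjoint. Let $F$ be a number field, and let $r'\colon\Gamma_F\to G'(\Qbar_\ell)$ be continuous with Zariski dense image. Then $r'$ has a continuous lift $r\colon\Gamma_F\to G(\Qbar_\ell)$ with Zariski dense image, whose action on $\Lie N$ comes from a motivic compatible system.
\end{corr}

\begin{proof}
Put $\g=\Lie N$. As before, conjugation gives a homomorphism $a\colon G'\to O=\Out(\g)$ and an isomorphism $G\simeq\Aut(\g)\times_OG'$. Take a symmetric family for $\g$, and put $\phi=(a\circ r')\cdot\delta^{-1}$. The homomorphism $(\rho_\ell,r')\colon\pi_1(X_\phi)\to G(\Qbar_\ell)$ has Zariski dense image, because the image of the geometric fundamental group is dense in $N$. Its image is a compact $\ell$-adic Lie group. Specializing at a point of $X_\phi(F)$ outside a thin set gives $r$.
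\end{proof}

\end{document}
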